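\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\title{The Cremona group of the plane is quasi-isometrically rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

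\begin{abstract}
Give the complex plane Cremona group the word metric defined by the linear maps and the standard quadratic involution. We prove that each of its quasi-isometries is at bounded distance from a field automorphism followed by a left multiplication. The proof recovers the points and lines of the plane from a parity condition on eight-dimensional flats.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Bir(\PP^2)$ be the group of birational transformations of the complex projective plane. By the Noether--Castelnuovo theorem \cite{Cas}, it is generated by $\Aut(\PP^2)=\mathrm{PGL}_3(\C)$ and the involution $\sigma\colon[x:y:z]\dashrightarrow[yz:xz:xy]$.

Zimmermann proved that $\Bir(\PP^2)$ is an amalgam of three algebraic groups modulo one relation, and deduced that it is compactly presented \cite{Zim}. Her motivation was to study the Cremona group by geometric group theory and to compare it with Lie groups. The basic question of that theory is how much of a group can be read off from its word metric at large scale. For simple Lie groups of higher rank \cite{KL,EF} and for most mapping class groups \cite{BKMM,Ham}, the answer is a rigidity theorem: all quasi-isometries are close to the obvious ones. We prove such a theorem for the Cremona group.

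We use the left-invariant word metric of the generating set $\Aut(\PP^2)\cup\{\sigma\}$. Every generating set of bounded degree that contains $\Aut(\PP^2)$ gives a bi-Lipschitz equivalent metric (Lemma~\ref{degree}). Examples are the set of all maps of degree at most two, and the union of the three algebraic groups of \cite{Zim}. For a field automorphism $\alpha\in\Aut(\C)$, let $f^\alpha$ be the map obtained by applying $\alpha$ to the coefficients of $f$.

\begin{ThmA}[Theorem~\ref{main}]
For every $L\geq1$ there is $R\geq 0$ with the following property. For every $L$-quasi-isometry $\varphi$ of $\Bir(\PP^2)$ there is a unique pair $g\in\Bir(\PP^2)$, $\alpha\in\Aut(\C)$ such that $\varphi(f)$ is within distance $R$ of $gf^\alpha$ for all $f$. The group of quasi-isometries modulo finite distance is
\[\QI(\Bir(\PP^2))\simeq\Bir(\PP^2)\rtimes\Aut(\C).\]
\end{ThmA}

The map $\varphi$ is not assumed to be continuous, algebraic, or compatible with composition. D\'eserti showed that $\Bir(\PP^2)\rtimes\Aut(\C)$ is the automorphism group of $\Bir(\PP^2)$ \cite{Des}, so the coarse metric has exactly the same symmetries as the group law. Theorem A also implies that any group quasi-isometric to $\Bir(\PP^2)$ maps to $\Bir(\PP^2)\rtimes\Aut(\C)$ with bounded kernel (Corollary~\ref{groups}). The compact generating sets of \cite{Zim} define a different metric, in which $\Aut(\PP^2)$ is unbounded. We do not treat that metric.

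Most earlier work on the large-scale geometry of $\Bir(\PP^2)$ uses its action on an infinite-dimensional hyperbolic space \cite{Can,CL}. Lonjou described the Voronoi cells of an orbit and their points at infinity \cite{LonV}. She also used Halphen twists to find quasi-flats in Wright's graph, and constructed a Gromov-hyperbolic graph on which the group acts \cite{LonH}. Blanc and Furter computed the word length with respect to de Jonqui\`eres maps \cite{BF19}. To our knowledge, the quasi-isometries have not been determined for any of these metrics.

We work in the graph $X$ of homaloidal nets, which is quasi-isometric to $\Bir(\PP^2)$. Let $S_h$ be the blow-up of nine general points of a plane, where $h$ denotes its anticanonical class. The nets without base-points on $S_h$ form a subset $F_h\subset X$ quasi-isometric to $\R^8$, which we call a \emph{Halphen flat}. A set $V$ of ten general points determines an infinite family $\cH(V)$ of such classes $h$. The key step towards Theorem A is the following.

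\begin{ThmB}[Proposition~\ref{permute} and Theorem~\ref{parity}]
Let $\varphi$ be a quasi-isometry of $X$.
\begin{enumerate}
\item There is a permutation $\varphi_*$ of the Halphen flats such that $\varphi(F_h)$ is at uniformly bounded Hausdorff distance from $F_{\varphi_*h}$.
\item For every set $V$ of ten general points and every smooth birational model $T$ of the plane with $K_T^2=1$, the number of $h\in\cH(V)$ such that $S_{\varphi_*h}$ dominates $T$ is finite and even.
\end{enumerate}
\end{ThmB}

Part (1) follows the strategy of Schwartz for rank one lattices \cite{Sch}, which Dru\c{t}u and Sapir extended to relatively hyperbolic spaces \cite{DS}. Part (2) turns coarse information into an exact statement. It is proved by a degree argument, in the spirit of the coarse topology of \cite{FS}. We then apply (2) to the flats that are as far as possible from a base-point, and obtain a collineation between projective planes. This last step was suggested by the topological rigidity of the Apollonian gasket (see \cite{LLMM}).

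Section~\ref{s:nets} introduces the graph $X$ and Section~\ref{s:flats} describes its Halphen flats. The two parts of Theorem B are proved in Sections~\ref{s:permute} and~\ref{s:parity}, and Theorem A in Section~\ref{s:rigid}. The ground field is $\C$ throughout.

\section{Description of the graph of nets}\label{s:nets}

A map $f$ between metric spaces is an \emph{$L$-quasi-isometric embedding} if
\[L^{-1}d(a,b)-L\leq d(f(a),f(b))\leq Ld(a,b)+L\]
for all $a,b$. It is an \emph{$L$-quasi-isometry} if moreover every point is within $L$ of its image. A subset is \emph{cobounded} if all points lie within some fixed distance of it. In proofs that involve such a map, \emph{bounded} and \emph{close} refer to constants depending only on $L$.

We recall the Picard--Manin space; see \cite{Can,CL}. A \emph{model} is a smooth projective surface with a birational map to $\PP^2$, up to isomorphism. A model $S'$ \emph{dominates} $S$ if the induced map $S'\dashrightarrow S$ is a morphism. Let $\cZ$ be the direct limit, under pull-back, of the spaces $\Pic(S)_\R$. Its intersection form has signature $(1,\infty)$. Given a model $S$, each $x\in\cZ$ is uniquely a finite sum
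\[x=x_S-\sum_p\lambda_pe_p,\qquad x_S\in\Pic(S)_\R,\quad\lambda_p=x\cdot e_p,\]
where $p$ runs over the proper and infinitely near points of $S$, and $e_p$ is the exceptional class of $p$. We say that $x$ \emph{lives on} $S$ if $x=x_S$. If $x$ is nef, then $x_S$ is nef, all $\lambda_p\geq0$, and $\lambda_q\leq\lambda_p$ whenever $q$ is infinitely near $p$.

The number $\kappa(x)=-K_{S'}\cdot x$ is the same for all models $S'$ on which $x$ lives. For any model $S$ we have
\begin{equation}\label{basic}
-K_S\cdot x=\kappa(x)+\sum\lambda_p,\qquad x^2=x_S^2-\sum\lambda_p^2.
\end{equation}

\begin{Def}
A \emph{plane} is a model isomorphic to $\PP^2$. A \emph{net} is the class $\ell\in\cZ$ of a line on a plane. It determines that plane, which we denote by $\PP_\ell$. Let $X$ be the set of nets, and let $\ell_0$ be the net of $\PP^2$ itself. We join $f(\ell_0)$ to $f\sigma(\ell_0)$ by an edge for each $f\in\Bir(\PP^2)$, and write $d$ for the graph metric on $X$.
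\end{Def}

The map $f\mapsto f(\ell_0)$ identifies $X$ with $\Bir(\PP^2)/\Aut(\PP^2)$, and $f(\ell_0)\cdot g(\ell_0)=\deg(f^{-1}g)$. If $d(f(\ell_0),g(\ell_0))=n$, then the word distance from $f$ to $g$ lies between $n$ and $2n+1$. So this map is a quasi-isometry.

A net $\ell$ is nef, with $\ell^2=1$ and $\kappa(\ell)=3$. By \eqref{basic} we have $-K_S\cdot\ell\geq3$. Equality holds exactly when $\ell$ lives on $S$, that is, when $S$ dominates $\PP_\ell$.

\begin{Lem}\label{degree}
For nets $\ell,\ell'$, each of the numbers $d(\ell,\ell')$ and $\ell\cdot\ell'$ is bounded by a function of the other.
\end{Lem}

\begin{proof}
Clearly $\ell\cdot\ell'\leq2^{d(\ell,\ell')}$. Conversely, the triples of forms of a given degree that define a birational map form a locally closed subset of a projective space \cite[\S2]{BF13}. By Chevalley's theorem, those that define a product of linear maps and at most $n$ factors $\sigma$ form a constructible subset. These subsets increase with $n$ and cover the whole set. Since $\C$ is uncountable, one of them is the whole set.
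\end{proof}

Let $\HH=\{x\in\cZ\mid x^2=1,\ x\cdot\ell_0>0\}$, with the metric $\cosh\dist(x,x')=x\cdot x'$. Every finite subset of $\HH$ lies in a finite-dimensional real hyperbolic subspace. In particular, each side of a triangle lies within distance $1$ of the union of the other two. For $u$ in the closed positive cone we have
\begin{equation}\label{busemann}
x'\cdot u\leq e^{\dist(x,x')}\,x\cdot u\qquad(x,x'\in\HH).
\end{equation}

\begin{Def}
A \emph{conic class} is the class of a fibre of a ruling of a model isomorphic to a Hirzebruch surface $\FF_n$. A \emph{Halphen class} is a class $h=-K_S$, where $S$ is any model with $K_S^2=0$. A \emph{cusp} is a class of either kind. The \emph{horoball} of a cusp $u$ is $B_u=\{x\in\HH\mid x\cdot u<1/2\}$.
\end{Def}

By \eqref{basic}, the nef classes living on $S$ are those with $x\cdot h=\kappa(x)$. Hence $h$ determines $S$, and we write $S=S_h$. Cusps are primitive isotropic integral vectors in the closed positive cone. Thus $\ell\cdot u\geq1$ for every net $\ell$, and $u\cdot u'\geq1$ for distinct cusps.

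\begin{Lem}\label{separation}
Let $u\neq u'$ be cusps. Then $x\cdot u+x\cdot u'\geq\sqrt2$ for all $x\in\HH$, so $B_u$ and $B_{u'}$ are disjoint. The set of nets with $\ell\cdot u\leq M$ and $\ell\cdot u'\leq M$ has diameter bounded in terms of $M$.
\end{Lem}

\begin{proof}
As $(u+u')^2\geq2$, we have $u+u'=ty$ with $y\in\HH$ and $t\geq\sqrt2$. Then $x\cdot u+x\cdot u'=t\cosh\dist(x,y)$. The second assertion now follows from Lemma~\ref{degree}.
\end{proof}

\section{General points and Halphen flats}\label{s:flats}

This section describes the Halphen flats and shows that a general set of nine points can always be enlarged.

\begin{Def}
A set of $n\geq3$ distinct points of a plane is \emph{general} if no three are collinear, and if this remains true after every finite sequence of quadratic transformations, each based at three of the current points. At each step, these three points are replaced by the base-points of the inverse map. We call sets of nine and ten points \emph{nine-sets} and \emph{ten-sets}.
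\end{Def}

\begin{Rmk}\label{classical}
The following facts are classical \cite{Nag}, \cite[Chapter VI]{DO}.
\begin{enumerate}
\item General sets exist for all $n$, and subsets of general sets are general.
\item Let $S\to\PP_\ell$ be the blow-up of a general set, with exceptional classes $e_1,\dots,e_n$. Let $W_n$ be the group generated by the permutations of the $e_i$ and the reflection in $\ell-e_1-e_2-e_3$. It fixes $K_S$. For every $w\in W_n$, the class $w\ell$ is a net, and $S\to\PP_{w\ell}$ is the blow-up of a general set with exceptional classes $we_i$.
\item Suppose that a model of Picard rank at least $4$ contains no smooth rational curve of self-intersection $\leq-2$. Then each of its birational morphisms to a plane is the blow-up of a general set. Indeed, an infinitely near point or a collinear triple, at any stage, would produce such a curve.
\end{enumerate}
\end{Rmk}

Let $h$ be a Halphen class and $S=S_h$. The quotient
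\[\EE_h=\{x\in\Pic(S)_\R\mid x\cdot h=1\}/\R h\]
is a Euclidean affine space of dimension $8$, with $|x-y|^2=-(x-y)^2$. Define
\[\rho_h\colon X\to\EE_h,\qquad\rho_h(\ell)=\ell_S/(\ell\cdot h).\]

\begin{Lem}\label{projection}
For all nets $\ell,\ell'$,
\[|\rho_h(\ell)-\rho_h(\ell')|^2\leq\frac{2\,\ell\cdot\ell'}{(\ell\cdot h)(\ell'\cdot h)}\leq|\rho_h(\ell)-\rho_h(\ell')|^2+3.\]
In particular $\rho_h$ is $1$-Lipschitz, and $d(\ell,\ell')$ is bounded in terms of $\ell\cdot h$, $\ell'\cdot h$ and $|\rho_h(\ell)-\rho_h(\ell')|$.
\end{Lem}

\begin{proof}
Put $a=\ell\cdot h\geq3$ and $a'=\ell'\cdot h\geq3$. Let $\lambda_p,\lambda'_p$ be the multiplicities of $\ell,\ell'$ over $S$. Computing the square of $\ell/a-\ell'/a'$ in two ways gives
\[\frac{2\,\ell\cdot\ell'}{aa'}=|\rho_h(\ell)-\rho_h(\ell')|^2+\frac1{a^2}+\frac1{a'^2}+\sum_p\Big(\frac{\lambda_p}{a}-\frac{\lambda'_p}{a'}\Big)^2.\]
The multiplicities are non-negative, with $\sum\lambda_p<a$ and $\sum\lambda'_p<a'$ by \eqref{basic}. So the last sum is at most $2$.
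\end{proof}

Let $F_h=\{\ell\in X\mid\ell\cdot h=3\}$ be the set of nets living on $S_h$. It is countable.

\begin{Lem}\label{flat}
For a Halphen class $h$, the following are equivalent.
\begin{enumerate}
\item $S_h$ is the blow-up of a general nine-set.
\item $\rho_h(X)$ is cobounded in $\EE_h$.
\item Every irreducible curve of negative self-intersection on $S_h$ is a $(-1)$-curve.
\end{enumerate}
If they hold, then $\rho_h\colon(F_h,d)\to\EE_h$ is a quasi-isometry with absolute constants.
\end{Lem}

\begin{proof}
Assume (1), and let $\ell$ be the corresponding net. The group $W_9$ acts on $\EE_h$ as the affine Weyl group of type $E_8$, hence properly and cocompactly. As $W_9\ell\subset F_h$, the set $\rho_h(F_h)$ is cobounded with an absolute constant. This gives (2). For the last assertion, cut a segment of $\EE_h$ into pieces of length at most $1$, approximate the division points by points of $\rho_h(F_h)$, and apply Lemma~\ref{projection}.

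Suppose that (3) fails. By adjunction there is a curve $C$ with $C^2<0$ and $h\cdot C\leq0$. Choose an isotropic $h^*\in\Pic(S_h)_\R$ with $h^*\cdot h=1$. For a net $\ell$, write
\[\ell_{S_h}/(\ell\cdot h)=h^*+v+sh,\qquad v\perp h,h^*.\]
The vector $v$ is a Euclidean coordinate of $\rho_h(\ell)$. This class is nef, so
\[2s\geq|v|^2,\qquad h^*\cdot C+v\cdot C+s\,h\cdot C\geq0.\]
If $h\cdot C<0$, these inequalities confine $v$ to a ball. If $h\cdot C=0$, they confine $v$ to a half-space, because $C\notin\R h$. So (2) fails.

Assume (3). A minimal model of $S_h$ is then $\PP^2$ or $\FF_0$, and in both cases $S_h$ dominates a plane. Remark~\ref{classical}(3) gives (1).
\end{proof}

\begin{Def}
Let $\cH$ be the set of Halphen classes that satisfy these conditions. The sets $F_h$ with $h\in\cH$ are the \emph{Halphen flats}. For a net $\ell$, put $J(\ell)=\{h\in\cH\mid\ell\in F_h\}$.
\end{Def}

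By Remark~\ref{classical}(3), the map $U\mapsto3\ell-\sum_{p\in U}e_p$ is a bijection from the set of general nine-sets $U\subset\PP_\ell$ to $J(\ell)$. We use it as an identification.

The next lemma uses restriction to an anticanonical curve, as in \cite{Har}. \emph{Very general} means outside a countable union of proper closed subsets.

\begin{Lem}\label{extension}
If $U$ is a general nine-set in a plane, then $U\cup\{z\}$ is general for a very general point $z$.
\end{Lem}

\begin{proof}
Fix a finite sequence of quadratic transformations, specified by triples of indices. The set of $z$ for which it can be carried out on $U\cup\{z\}$, with no collinear triple at any stage, is Zariski open. There are countably many such sequences. So it is enough to find one $z$ for which $U\cup\{z\}$ is general.

Let $S=S_h$ be the blow-up of $U$. By Riemann--Roch there is a divisor $D\in|h|$. A curve $C$ with $h\cdot C<0$ would be a component of $D$ with $C^2<0$, which Lemma~\ref{flat}(3) excludes. So $h$ is nef, and each component $C$ of $D$ has $h\cdot C=0$. Then $C^2\geq0$ by the same lemma, and $C\in\R h$ by the Hodge index theorem. Since $h$ is primitive, $D$ is an integral curve, of arithmetic genus $1$.

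The smooth locus of $D$ embeds into $\Pic(D)$. The group $\Pic^0(D)$ is an elliptic curve, $\C^*$ or $\C$, so its torsion is countable. We can therefore choose a smooth point $z\in D$, off the exceptional curves, such that no non-zero multiple of $z$ is the restriction of an element of $\Pic(S)$.

Let $A$ be the blow-up of $z$, and $D'\in|-K_A|$ the strict transform of $D$. Suppose that $C\subset A$ is a smooth rational curve with $C^2\leq-2$. Then $C\neq D'$ and $C\cdot D'=C^2+2\leq0$, so $C$ is disjoint from $D'$. Writing $C=C_S-\mu e_z$, we get $C_S|_D\sim\mu z$, hence $\mu=0$. Then $C$ is a curve on $S$ that contradicts Lemma~\ref{flat}(3). Now apply Remark~\ref{classical}(3).
\end{proof}

A \emph{move} replaces a nine-set by another one such that their union is a general ten-set.

\begin{Cor}\label{moves}
Let $\Omega$ be a finite subset of a plane.
\begin{enumerate}
\item Any set of at most four points, no three collinear, is contained in a general nine-set whose other points avoid $\Omega$.
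\item Any two general nine-sets disjoint from $\Omega$ are joined by a sequence of moves through nine-sets disjoint from $\Omega$. If both contain a point $p$, then the intermediate sets can be chosen to contain $p$.
\end{enumerate}
\end{Cor}

\begin{proof}
For (1), an automorphism of the plane takes some general nine-set to one containing the given points. Replace its other points, one at a time, by very general points. For (2), replace the points other than $p$ in the same way, using the same new points for both sets.
\end{proof}

\section{Quasi-isometries permute the Halphen flats}\label{s:permute}

We first show that every quasi-flat of $X$ stays near a horoball. We then rule out conic horoballs for the images of Halphen flats.

\begin{Lem}\label{ruled}
Let $y$ be a nef rational class with $\kappa(y)\geq0$, and let $c$ be a conic class with $y\cdot c=2$. There is a model $Y\simeq\FF_n$, ruled by $c$, such that
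\[y=-K_Y+\nu c-\sum\lambda_pe_p,\qquad0\leq\lambda_p\leq1,\quad\nu\geq n-2.\]
Moreover,
\begin{equation}\label{identity}
\kappa(y)=K_Y^2+2\nu-\sum\lambda_p,\qquad y^2=\kappa(y)+2\nu+\sum\lambda_p(1-\lambda_p),
\end{equation}
and there is a net $\ell$ with $\ell\cdot c=1$ and $y\cdot\ell\leq y^2+4$.
\end{Lem}

\begin{proof}
For Hirzebruch models $Y$ ruled by $c$, the numbers $-K_Y\cdot y$ are non-negative and have a common denominator. Choose $Y$ that minimises this number. An elementary transformation at $p\in Y$ changes it by $2-2\lambda_p$, so all $\lambda_p\leq1$. Since $y\cdot c=-K_Y\cdot c$, we have $y_Y=-K_Y+\nu c$ for some $\nu$. Intersecting with a section of square $-n$ gives $\nu\geq n-2$. Equations \eqref{identity} follow from \eqref{basic}, and show that $2\nu\leq y^2$.

Let $s$ be the class of a section of square $n$, so that $y\cdot s=n+2+\nu$. If $n\geq1$, elementary transformations at $n-1$ sufficiently general points $q_i$ lead to $\FF_1$. Thus $\ell=s-\sum e_{q_i}$ is a net, and $y\cdot\ell\leq 2\nu+4$. If $n=0$, take $\ell=s+c-e_q$ for a point $q$; then $y\cdot\ell\leq\nu+4$.
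\end{proof}

Call $x\in\HH$ \emph{thick} if it lies on a geodesic segment between two nets and in no horoball. The next lemma is a coarse counterpart of the results of \cite{LonV}. We prove it with the Sarkisov degree.

\begin{Lem}\label{thick}
Every thick point is within an absolute hyperbolic distance of a net.
\end{Lem}

\begin{proof}
Move the point slightly along its segment. We obtain a point $x=y/\sqrt{y^2}$ with $y$ rational and with $x\cdot u\geq1/4$ for every cusp $u$, by \eqref{busemann}. The class $y$ is nef and $\kappa(y)>0$. The numbers $y\cdot\ell/3$, for nets $\ell$, and $y\cdot c/2$, for conic classes $c$, are positive and have a common denominator. Scale $y$ so that the least of them is $1$.

Suppose that the minimum is attained at a net $\ell$, and put $Y=\PP_\ell$. Then $y_Y=-K_Y$. Intersecting with the conic classes $\ell-e_p$ gives $\lambda_p\leq1$. So \eqref{identity} holds with $\nu=0$, and $y\cdot\ell=3$.

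Suppose that it is attained at a conic class $c$, and take $Y,\ell$ from Lemma~\ref{ruled}. Then $\nu\geq0$. For $n\geq2$ this is part of that lemma. For $n=1$ the class $s$ is a net and $y\cdot s=3+\nu$. For $n=0$ it is a conic class and $y\cdot s=2+\nu$. Also, $x\cdot c\geq1/4$ gives $y^2\leq64$, so $y\cdot\ell\leq68$.

In both cases it remains to bound $y^2$ from below. Assume that $y^2<1/2$, and let $I=\{p\mid\lambda_p>1/2\}$. By \eqref{identity},
\[\big||I|-K_Y^2\big|\leq\kappa(y)+2\nu+2\sum\lambda_p(1-\lambda_p)\leq2y^2<1.\]
If a point of $I$ is infinitely near $p$, then $p\in I$. So we may blow up $I$, and the resulting model has $K^2=0$. Its Halphen class $h$ satisfies
\[y\cdot h=\kappa(y)+\sum_{p\notin I}\lambda_p\leq2y^2.\]
Hence $1/4\leq x\cdot h\leq2\sqrt{y^2}$. So $y^2\geq1/64$ in every case, and $x\cdot\ell\leq8\cdot68$.
\end{proof}

For each thick point $x$ we fix a net $\bar x$ given by this lemma.

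\begin{Lem}\label{log}
Let $v_0,\dots,v_n$ be nets with $d(v_i,v_{i+1})\leq L$, and let $x$ be a thick point of the segment $[v_0,v_n]$. Then $d(\bar x,v_j)\leq C\log(j+2)$ for some $j$, where $C$ depends only on $L$.
\end{Lem}

\begin{proof}
We claim that, in a triangle whose vertices are nets, a thick point of one side is within hyperbolic distance $3$ of a thick point of another side. It is within distance $1$ of a point $x'$ of another side. If $x'$ is not thick, then $x'\in B_u$ for some $u$, and $x'\cdot u\geq1/(2e)$ by \eqref{busemann}. Parametrise the geodesic carrying this side by arc length from $x'$. The intersection number with $u$ has the form $ae^t+be^{-t}$ with $a,b\geq0$, and we may orient the geodesic so that $a\geq1/(4e)$. It therefore reaches the value $1/2$ at a first time $t\in(0,2)$. The corresponding point belongs to the side, since the endpoints are outside $B_u$. It is thick by Lemma~\ref{separation}. This proves the claim.

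By Lemma~\ref{degree}, each application of the claim moves the associated net by a bounded distance in $X$. Apply it to cut $[v_0,v_n]$ at $v_1$, then $[v_1,v_n]$ at $v_2$, then $[v_2,v_n]$ at $v_4$, and so on. After $O(\log(i+2))$ steps we reach a thick point on a segment $[v_i,v_k]$ with $i\leq k\leq\max(2i,1)$. Halving the interval of indices $O(\log(i+2))$ times, we reach a thick point on a segment $[v_j,v_{j+1}]$ with $j\geq i$. Its net is close to $v_j$.
\end{proof}

\begin{Prop}\label{quasiflat}
Let $f\colon\R^8\to X$ be an $L$-quasi-isometric embedding. There is a cusp $u$ such that $f(a)\cdot u$ is bounded, in terms of $L$, for all $a\in\R^8$.
\end{Prop}

\begin{proof}
Let $x$ be a thick point of $[f(a),f(b)]$. We first show that $x$ is close to an endpoint. Choose $p\in\R^8$ that minimises $r=d(\bar x,f(p))$. For all $q$ we then have
\[d(\bar x,f(q))\geq\max\big(r,\tfrac12d(f(p),f(q))\big).\]
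We may assume that $|a-p|\leq|b-p|$. Go from $a$ radially away from $p$ to the sphere with centre $p$ through $b$, and then along a shortest arc of that sphere to $b$. After length $t$, this path is at distance at least $(|a-p|+t)/5$ from $p$. Apply Lemma~\ref{log} to the images of its points at integer lengths and of its endpoint. We obtain $j\geq0$ with
\[\max\Big(r,\frac{|a-p|+j-1}{10L}-L\Big)\leq C\log(j+2).\]
This bounds $j$, and then $r$ and $|a-p|$. So $\bar x$, and hence $x$, is close to $f(a)$.

If $|a-b|$ is large, then $[f(a),f(b)]$ is long by Lemma~\ref{degree}. After removing pieces of bounded length at both ends, it is covered by the disjoint open horoballs. It therefore lies in a single one, say $B_{u(a,b)}$. By \eqref{busemann}, both $f(a)\cdot u(a,b)$ and $f(b)\cdot u(a,b)$ are bounded.

If $|b-b'|\leq1$, then $f(b)\cdot u(0,b')$ is bounded too. Lemma~\ref{separation}, applied to $f(0)$ and $f(b)$, shows that $u(0,b)=u(0,b')$ once $|b|$ exceeds a constant. The complement of a ball in $\R^8$ is connected, so $u(0,b)$ is a fixed cusp $u$ there. Thus $f(b)\cdot u$ is bounded outside a ball of bounded radius, and hence everywhere.
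\end{proof}

\begin{Lem}\label{borsuk}
Let $f\colon\R^8\to\R^8$ be continuous, and suppose that $|f(a)-f(b)|\to\infty$ as $|a-b|\to\infty$. Then $f$ is proper and has odd degree. In particular it is surjective.
\end{Lem}

\begin{proof}
The maps $a\mapsto f(a)-f(-ta)$, for $0\leq t\leq1$, form a proper homotopy from $f-f(0)$ to an odd map. An odd map has odd degree by Borsuk's theorem.
\end{proof}

\begin{Prop}[Theorem B (1)]\label{permute}
Let $\varphi$ be an $L$-quasi-isometry of $X$. There is a unique permutation $\varphi_*$ of $\cH$ such that $\varphi(F_h)$ and $F_{\varphi_*h}$ are at finite Hausdorff distance for all $h$. This distance is bounded in terms of $L$.
\end{Prop}

\begin{proof}
Let $\psi$ be a quasi-inverse of $\varphi$. Fix $h\in\cH$, let $\iota\colon\EE_h\to F_h$ be a quasi-inverse of $\rho_h$, and put $f=\varphi\iota$. Proposition~\ref{quasiflat} gives a cusp $u$ with $f(a)\cdot u$ bounded.

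Suppose that $u$ is a conic class. Applying Lemma~\ref{ruled} to the classes $2f(a)/(f(a)\cdot u)$, we may replace each value of $f$ by a close net, so that $f(a)\cdot u=1$ for all $a$. Then $u$ is the class of a pencil of lines in each plane $\PP_{f(a)}$. There are only countably many of these planes. For $j\geq1$, choose very general points $z_1,\dots,z_{2j}$ of $\PP^2$ and view them in each of these planes. Then
\[f_j(a)=f(a)+ju-e_{z_1}-\dots-e_{z_{2j}}\]
is the net of a de Jonqui\`eres map of $\PP_{f(a)}$ of degree $j+1$. We have
\begin{equation}\label{parallel}
f_j(a)\cdot f_j(b)=f(a)\cdot f(b),\qquad f_j(a)\cdot f(b)=f(a)\cdot f(b)+j.
\end{equation}

Put $g_j=\psi f_j$. By the second equality, $\rho_hg_j$ is at finite distance, depending on $j$, from the identity of $\EE_h$. So there are $a,b$ with $|a-b|=1$ and $|\rho_hg_j(a)-\rho_hg_j(b)|\geq1/2$. By the first equality, $g_j(a)\cdot g_j(b)$ is bounded independently of $j$. The left inequality of Lemma~\ref{projection} now bounds $g_j(a)\cdot h$ independently of $j$. By Lemmas~\ref{projection} and~\ref{flat}, the net $g_j(a)$ is close to $F_h$. Hence $f_j(a)$ is close to a value of $f$, still independently of $j$. For large $j$ this contradicts \eqref{parallel}.

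So $u$ is a Halphen class. Using a partition of unity, choose a continuous map $\EE_h\to\EE_u$ close to $\rho_uf$. By Lemma~\ref{projection} it satisfies the hypothesis of Lemma~\ref{borsuk}. Thus every point of $\EE_u$ is close to $\rho_uf(\EE_h)$, and $u\in\cH$ by Lemma~\ref{flat}. Lemma~\ref{projection} then shows that $\varphi(F_h)$ and $F_u$ are at bounded Hausdorff distance. Put $\varphi_*h=u$.

By Lemma~\ref{separation}, distinct Halphen flats are at infinite Hausdorff distance. This gives uniqueness, and shows that $\psi_*$ is inverse to $\varphi_*$.
\end{proof}

\section{A parity relation between Halphen flats}\label{s:parity}

Let $V\subset\PP_\ell$ be a general ten-set and $A$ its blow-up, with exceptional classes $e_1,\dots,e_{10}$. Put $h_0=-K_A+e_{10}$ and
\[\cH(V)=W_{10}\,h_0.\]
By Remark~\ref{classical} we have $\cH(V)\subset\cH$ and $wW_9\ell\subset F_{wh_0}$. Every element of $\cH(V)$ has the form $-K_A+E$ for a $(-1)$-curve $E\subset A$. All nine-sets contained in $V$ belong to $\cH(V)$.

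Let $T$ be a model with $K_T^2=1$, so that $-K_T\in\HH$. The subspace $K_T^\perp\subset\Pic(T)_\R$ is negative definite of dimension $8$. We identify it with $\R^8$ and denote by
\[\pi\colon\cZ\to\R^8\]
the orthogonal projection.

\begin{Lem}\label{proper}
\begin{enumerate}
\item If $x$ is a convex combination of nets, then
\[6(-K_T\cdot x)\leq|\pi(x)|^2+x^2+9.\]
\item For $h\in\cH$, we have $\pi(h)=0$ if and only if $S_h$ dominates $T$. In this case $\pi$ induces an affine isomorphism $\EE_h\to\R^8$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write a nef class as $x=-tK_T+\pi(x)-\sum\lambda_pe_p$, where $t=-K_T\cdot x$. Then $\lambda_p\geq0$ and $\sum\lambda_p=t-\kappa(x)$.

In (1) we have $\kappa(x)=3$. Hence $x^2\geq t^2-|\pi(x)|^2-(t-3)^2$, which is the required inequality.

In (2), the class $h$ is nef by the proof of Lemma~\ref{extension}, and $\kappa(h)=h^2=0$. If $\pi(h)=0$, then $\sum\lambda_p=t$ and $\sum\lambda_p^2=t^2$. So exactly one multiplicity is non-zero, necessarily at a proper point $p\in T$. Since $h$ is primitive, $h=-K_T-e_p$, and $S_h$ is the blow-up of $p$. Conversely, if $S_h$ dominates $T$, then $h$ has this form and $\pi(h)=0$. The orthogonal complement of $h$ in $\Pic(S_h)_\R$ is then $K_T^\perp\oplus\R h$, which gives the last assertion.
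\end{proof}

We will use the degree modulo $2$ of proper continuous maps from $8$-manifolds to $\R^8$. It is invariant under proper homotopy. If $M$ is a $9$-manifold with boundary and $M\to\R^8$ is proper, then the degrees on the components of $\partial M$ are almost all zero and their sum is zero.

\begin{Thm}[Theorem B (2)]\label{parity}
Let $\varphi$ be a quasi-isometry of $X$, and let $V$ and $T$ be as above. The number of $h\in\cH(V)$ such that $S_{\varphi_*h}$ dominates $T$ is finite and even.
\end{Thm}

\begin{proof}
The space $K_A^\perp\subset\Pic(A)_\R$ has signature $(1,9)$. The group $W_{10}$ acts on the associated hyperbolic $9$-space as the reflection group of type $E_{10}=T_{2,3,7}$. Its fundamental domain is a simplex with exactly one ideal vertex, namely $h_0$, whose stabiliser is $W_9$ \cite[\S6.8--6.9]{Hum}.

Remove a $W_{10}$-invariant family of small open horoballs with disjoint closures, centred at the elements of $\cH(V)$. What remains is a $9$-manifold $M$, whose boundary components are horospheres $\partial_h\simeq\R^8$ indexed by $h\in\cH(V)$. The truncated simplex $M_0$ is a compact fundamental domain. For $m\in M$ choose $w_m\in W_{10}$ with $m\in w_mM_0$, and put $g(m)=\varphi(w_m\ell)$. This map has three properties.
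\begin{enumerate}
\item[(a)] Points at distance at most $2$ have close images. This holds because the action on $M$ is proper and cocompact.
\item[(b)] We have $-K_T\cdot g(m)\to\infty$ as $m$ leaves the compact subsets of $M$. Indeed, $W_{10}$ preserves the lattice $\Pic(A)$ and $\ell^\perp$ is definite, so for each $D$ only finitely many $w$ satisfy $w\ell\cdot\ell\leq D$. Now use Lemma~\ref{degree}.
\item[(c)] If $u=\varphi_*h$, then $g|_{\partial_h}$ is close to a quasi-isometry from the Euclidean space $\partial_h$ to $F_u$. Indeed, $w_mh_0=h$ for $m\in\partial_h$, and the stabiliser of $h$ acts properly and cocompactly on both $\partial_h$ and $\EE_h$. So $m\mapsto w_m\ell$ is a quasi-isometry $\partial_h\to F_h$ by Lemma~\ref{flat}, and Proposition~\ref{permute} applies.
\end{enumerate}

Choose a locally finite partition of unity $(\theta_i)$ on $M$, with $\theta_i$ supported within distance $1$ of a point $m_i$. Put
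\[G(m)=\sum_i\theta_i(m)\,g(m_i)\in\cZ.\]
By (a), $G(m)^2$ is bounded. By (b), $-K_T\cdot G(m)\to\infty$. Lemma~\ref{proper}(1) shows that the continuous map $\pi G\colon M\to\R^8$ is proper. It therefore suffices to prove that the degree of $\pi G$ on $\partial_h$ is odd exactly when $S_u$ dominates $T$, where $u=\varphi_*h$.

For each $i$ such that $\theta_i$ is non-zero somewhere on $\partial_h$, choose a net $g_i\in F_u$ close to $g(m_i)$. Put $G'=\sum\theta_ig_i$ on $\partial_h$. Along the straight homotopy from $G$ to $G'$, the classes are convex combinations of nets close to $g(m)$. By Lemma~\ref{proper}(1) again, $\pi G$ and $\pi G'$ are properly homotopic on $\partial_h$.

The map $G'/3$ takes its values in the solid paraboloid
\[Q=\{x\in\Pic(S_u)_\R\mid x\cdot u=1,\ x^2\geq0\}.\]
By (c) and Lemma~\ref{flat}, its composition with the projection $Q\to\EE_u$ is a continuous quasi-isometry. This composition is proper and has odd degree, by Lemma~\ref{borsuk}.

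If $S_u$ dominates $T$, it follows from Lemma~\ref{proper}(2) that $\pi G'$ has odd degree.

Otherwise $\pi(u)\neq0$. The set $Q$ is closed and convex, and $u$ is its only recession direction. So the linear map $\pi$ is proper on $Q$. The map
\[\partial_h\times[0,\infty)\to Q,\qquad(m,s)\mapsto G'(m)/3+su\]
is proper too, since a bound on its value bounds first $m$ and then $s$. Thus $\pi G'$ extends to a proper map on a half-space with boundary $\partial_h$, and its degree is zero.
\end{proof}

\section{The Cremona group is quasi-isometrically rigid}\label{s:rigid}

We now show that $\varphi_*$, which acts on nine-sets, is induced by maps on points.

\begin{Prop}\label{points}
Let $\varphi$ be an $L$-quasi-isometry of $X$ with quasi-inverse $\psi$. Let $\ell'$ be a net, and put $o=\psi(\ell')$. There is a net $\ell$ close to $o$ with the following property. If $\Omega$ is the finite set of points $p\in\PP_\ell$ with $o\cdot e_p>0$, then there is an injective map
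\[\beta\colon\PP_\ell\setminus\Omega\to\PP_{\ell'}\]
such that $\varphi_*U=\beta(U)\in J(\ell')$ for every general nine-set $U\subset\PP_\ell\setminus\Omega$.
\end{Prop}

\begin{proof}
We write $U+z$ and $U-p$ for adding and removing a point.

\emph{Step 1: an extremal flat.} Let $\mathcal Y=\varphi_*^{-1}J(\ell')$. For $h\in\mathcal Y$ the net $o$ is close to $F_h$, so the integer $h\cdot o$ is bounded. Let $\mu$ be its maximum on $\mathcal Y$.

Take any $h\in\mathcal Y$ with $h\cdot o=\mu$, and represent it by a general nine-set $U$ in some plane. Let $z$ be any point of that plane such that $V=U+z$ is general and $o\cdot e_z=0$. Such points exist by Lemma~\ref{extension}. Let $A$ be the blow-up of $V$, so that $h=-K_A+e_z$.

Write $\varphi_*h=U'=\{q_1,\dots,q_9\}\subset\PP_{\ell'}$, and let $T_i$ be the blow-up of $U'-q_i$. The surface $S_{\varphi_*h}$ dominates $T_i$. By Theorem~\ref{parity} there is a second class
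\[h_i=-K_A+E_i\in\cH(V),\qquad h_i\neq h,\]
such that $S_{\varphi_*h_i}$ dominates $T_i$. Thus $h_i\in\mathcal Y$, and $\varphi_*h_i$ is obtained from $U'$ by replacing $q_i$ with a new point. In particular, the $(-1)$-curves $E_1,\dots,E_9,e_z$ are distinct.

We have $h_i\cdot o=\mu+E_i\cdot o$. Since $o$ is nef and $\mu$ is maximal, $E_i\cdot o=0$. As $o_A^2\geq1$, the ten curves lie in a negative definite subspace, so they are pairwise disjoint. The Picard rank of $A$ is $11$, so contracting them gives a plane $\PP_\ell$, and $o_A=(o\cdot\ell)\ell$. Hence $\mu=3\,o\cdot\ell$, and $\ell$ is close to $o$. Moreover $h\in J(\ell)$, and its nine-set in $\PP_\ell$ avoids $\Omega$. We fix this net $\ell$.

\emph{Step 2: propagation.} From now on, all sets $U,V$ lie in $\PP_\ell\setminus\Omega$. Every general nine-set there has intersection number $3\,o\cdot\ell=\mu$ with $o$.

Suppose that $U\in\mathcal Y$ and that $V=U+z$ is general. Step 1 applies to $U$ and $z$. Here $o_A$ is a positive multiple of $\ell$, so the $E_i$ are exactly the exceptional curves of the nine points of $U$. Therefore all nine-sets contained in $V$ belong to $\mathcal Y$. Moreover, with $U'=\varphi_*U$, there is a bijection $\beta_V\colon U\to U'$ such that
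\[\varphi_*(V-p)=U'-\beta_V(p)+z'_p,\qquad z'_p\notin U',\]
for all $p\in U$. By Corollary~\ref{moves}(2), all general nine-sets in $\PP_\ell\setminus\Omega$ belong to $\mathcal Y$. So the formula holds for every $U$ and $z$ with $U+z$ general. In particular:
\begin{equation}\label{adjacent}
\text{the images of two nine-sets related by a move share exactly eight points.}
\end{equation}
Applied to $V-p$ and $V-q$, this shows that $z'_p=z'_q$. Call this point $\beta_V(z)$. We have obtained an injection $\beta_V\colon V\to\PP_{\ell'}$ such that
\[\varphi_*(V-p)=\beta_V(V-p)\qquad\text{for all }p\in V.\]
This property determines $\beta_V$.

\emph{Step 3: gluing.} Let $V_1=U+z_1$ and $V_2=U+z_2$ be distinct general ten-sets, and let $p\in U$. We claim that $\beta_{V_1}(p)=\beta_{V_2}(p)$.

Assume first that $U-p+z_1+z_2$ is general. The points $z_i'=\beta_{V_i}(z_i)$ are distinct. Otherwise the nine-sets in $V_1$ and those in $V_2$ would have the same ten images, although $\varphi_*$ is injective. By \eqref{adjacent}, the two sets
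\[\varphi_*(U-p+z_i)=U'-\beta_{V_i}(p)+z_i',\qquad i=1,2,\]
share eight points. This forces $\beta_{V_1}(p)=\beta_{V_2}(p)$. In the remaining case, compare both $V_1$ and $V_2$ with $U+z_3$ for a very general $z_3$, using Lemma~\ref{extension}. This proves the claim.

By Corollary~\ref{moves}(2), the point $\beta_V(p)$ is now the same for all general ten-sets $V$ containing $p$. Call it $\beta(p)$. Any two points of $\PP_\ell\setminus\Omega$ lie in a common $V$, so $\beta$ is defined everywhere and is injective.
\end{proof}

The group $\widehat G=\Bir(\PP^2)\rtimes\Aut(\C)$ acts on the set of models. It therefore acts on $\cZ$, on $\cH$, and by isometries on $X$. The element $(g,\alpha)$ sends $f(\ell_0)$ to $gf^\alpha(\ell_0)$. Since $f\mapsto f(\ell_0)$ is a quasi-isometry, Theorem A takes the following form.

\begin{Thm}[Theorem A]\label{main}
Every $L$-quasi-isometry $\varphi$ of $X$ is at finite distance from a unique element of $\widehat G$. This distance is bounded in terms of $L$.
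\end{Thm}

\begin{proof}
\emph{Step 1: a bijection of nets.} Say that $\varphi_*$ \emph{carries} $\ell$ to $\ell'$ if there is an injection $\beta$ as in Proposition~\ref{points}, defined outside some finite subset of $\PP_\ell$.

Suppose that $\varphi_*$ carries $\ell_1$ to $\ell_2$, and that $\varphi_*^{-1}$ carries $\ell_2$ to $\ell_3$. Then every general nine-set of $\PP_{\ell_1}$ that avoids a certain finite set belongs to $J(\ell_3)$. Choose one, $h$, that also avoids the points $p$ with $\ell_3\cdot e_p>0$. Then $3=h\cdot\ell_3=3\,\ell_1\cdot\ell_3$, so $\ell_1=\ell_3$. The same holds with $\varphi_*$ and $\varphi_*^{-1}$ exchanged.

Apply Proposition~\ref{points} to $\varphi$ and to a quasi-inverse $\psi$. We obtain maps $\Psi,\Phi\colon X\to X$, close to $\psi,\varphi$ respectively, such that $\varphi_*$ carries $\Psi(\ell')$ to $\ell'$ and $\varphi_*^{-1}$ carries $\Phi(\ell)$ to $\ell$. By the previous paragraph, if $\varphi_*$ carries $\ell$ to $\ell'$ then $\ell'=\Phi(\ell)$. Symmetrically, if $\varphi_*^{-1}$ carries $\ell'$ to $\ell$ then $\ell=\Psi(\ell')$. Hence $\Phi$ and $\Psi$ are mutually inverse bijections.

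\emph{Step 2: collineations.} Apply Proposition~\ref{points} again, now with $\Psi$ as the quasi-inverse. The net $\ell$ that it produces satisfies $\Phi(\ell)=\ell'$, so $\ell=\Psi(\ell')=o$ and $\Omega$ is empty. Thus for every net $\ell$ we have an injection
\[\beta_\ell\colon\PP_\ell\to\PP_{\Phi(\ell)}\]
that induces $\varphi_*$ on all of $J(\ell)$. Likewise there is an injection in the opposite direction that induces $\varphi_*^{-1}$. Both compositions preserve every general nine-set. By Corollary~\ref{moves}(1), each point is the intersection of two general nine-sets, so both compositions are the identity.

Hence $\beta_\ell$ is a bijection that preserves general nine-sets in both directions. Three distinct points are non-collinear if and only if they lie in a general nine-set. So $\beta_\ell$ is a collineation.

By the fundamental theorem of projective geometry, the collineations of $\PP^2$ form the group $\Aut(\PP^2)\rtimes\Aut(\C)$. After composing $\varphi$ with an element of $\widehat G$, we may therefore assume that $\Phi(\ell_0)=\ell_0$ and that $\beta_{\ell_0}$ is the identity.

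\emph{Step 3: $\Phi$ is the identity.} Suppose that $\Phi(\ell)=\ell$ and that $\beta_\ell$ is the identity. Let $\ell_1$ be a neighbour of $\ell$. The map $\PP_\ell\dashrightarrow\PP_{\ell_1}$ is quadratic, with three proper base-points $p_1,p_2,p_3$. Let $q_1,q_2,q_3$ be the base-points of its inverse.

Any general nine-set $U$ containing $p_1,p_2,p_3$ belongs to $J(\ell_1)$ and is fixed by $\varphi_*$. So $\Phi(\ell_1)$ lives on the blow-up of $U$. Choose the other six points of $U$ so that $\Phi(\ell_1)$ has multiplicity zero at them. It follows that $\Phi(\ell_1)$ lives on the blow-up of $p_1,p_2,p_3$. The only nets on this del Pezzo surface of degree $6$ are $\ell$ and $\ell_1$. As $\Phi$ is injective, $\Phi(\ell_1)=\ell_1$.

Every general nine-set of $\PP_{\ell_1}$ containing $q_1,q_2,q_3$ belongs to $J(\ell)$, and so is preserved by $\beta_{\ell_1}$. Take intersections of such sets, using Corollary~\ref{moves}(1). We find that $\beta_{\ell_1}$ preserves $\{q_1,q_2,q_3\}$, and also $\{q_1,q_2,q_3,q\}$ for each point $q$ off the three lines $q_iq_j$. It thus fixes all these points $q$. Being a collineation, it is the identity.

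The graph $X$ is connected, so $\Phi$ is the identity. Since $\varphi$ is close to $\Phi$, this proves existence and the bound.

\emph{Step 4: uniqueness.} Suppose that $g\in\widehat G$ is at finite distance from the identity of $X$. By Proposition~\ref{permute} it fixes $\cH$ pointwise. Then $J(g\ell_0)=J(\ell_0)$, so $g\ell_0=\ell_0$ by the computation in Step 1. Thus $g$ is a collineation of $\PP^2$ that preserves every general nine-set, and $g=1$.
\end{proof}

\begin{Cor}\label{groups}
Let $\Gamma$ be a group with the word metric of some generating set, and suppose that $\Gamma$ is quasi-isometric to $\Bir(\PP^2)$. Then there is a homomorphism $\Gamma\to\Bir(\PP^2)\rtimes\Aut(\C)$ whose orbit maps $\Gamma\to X$ are quasi-isometries. In particular, its kernel is bounded.
\end{Cor}

\begin{proof}
Let $q\colon\Gamma\to X$ be a quasi-isometry with quasi-inverse $\bar q$. The maps $x\mapsto q(\gamma\bar q(x))$, for $\gamma\in\Gamma$, are quasi-isometries of $X$ with uniform constants. By Theorem~\ref{main}, each is uniformly close to an element $g_\gamma\in\widehat G$. Uniqueness shows that $\gamma\mapsto g_\gamma$ is a homomorphism. Finally, $g_\gamma(q(1))$ is uniformly close to $q(\gamma)$.
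\end{proof}

\begin{thebibliography}{BKMM12}

\bibitem[BKMM12]{BKMM} J.~Behrstock, B.~Kleiner, Y.~Minsky, L.~Mosher: \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem[BF13]{BF13} J.~Blanc, J.-P.~Furter: \emph{Topologies and structures of the Cremona groups}, Ann. of Math. 178 (2013).

\bibitem[BF19]{BF19} J.~Blanc, J.-P.~Furter: \emph{Length in the Cremona group}, Ann. H. Lebesgue 2 (2019).

\bibitem[Can11]{Can} S.~Cantat: \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. 174 (2011).

\bibitem[CL13]{CL} S.~Cantat, S.~Lamy: \emph{Normal subgroups in the Cremona group}, Acta Math. 210 (2013).

\bibitem[Cas01]{Cas} G.~Castelnuovo: \emph{Le trasformazioni generatrici del gruppo cremoniano nel piano}, Atti R. Accad. Sci. Torino 36 (1901).

\bibitem[D\'es06]{Des} J.~D\'eserti: \emph{Sur les automorphismes du groupe de Cremona}, Compos. Math. 142 (2006).

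\bibitem[DO88]{DO} I.~Dolgachev, D.~Ortland: \emph{Point sets in projective spaces and theta functions}, Ast\'erisque 165 (1988).

\bibitem[DS05]{DS} C.~Dru\c{t}u, M.~Sapir: \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem[EF97]{EF} A.~Eskin, B.~Farb: \emph{Quasi-flats and rigidity in higher rank symmetric spaces}, J. Amer. Math. Soc. 10 (1997).

\bibitem[FS96]{FS} B.~Farb, R.~Schwartz: \emph{The large-scale geometry of Hilbert modular groups}, J. Differential Geom. 44 (1996).

\bibitem[Ham05]{Ham} U.~Hamenst\"adt: \emph{Geometry of the mapping class groups III: Quasi-isometric rigidity}, arXiv:math/0512429.

\bibitem[Har85]{Har} B.~Harbourne: \emph{Blowings-up of $\PP^2$ and their blowings-down}, Duke Math. J. 52 (1985).

\bibitem[Hum90]{Hum} J.~Humphreys: \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem[KL97]{KL} B.~Kleiner, B.~Leeb: \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

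\bibitem[LLMM23]{LLMM} R.~Lodge, M.~Lyubich, S.~Merenkov, S.~Mukherjee: \emph{On dynamical gaskets generated by rational maps, Kleinian groups, and Schwarz reflections}, Conform. Geom. Dyn. 27 (2023).

\bibitem[Lon17]{LonV} A.~Lonjou: \emph{Pavage de Vorono\"{\i} associ\'e au groupe de Cremona}, arXiv:1710.01368.

\bibitem[Lon19]{LonH} A.~Lonjou: \emph{Sur l'hyperbolicit\'e de graphes associ\'es au groupe de Cremona}, \'Epijournal G\'eom. Alg\'ebrique 3 (2019), Art.~11.

\bibitem[Nag60]{Nag} M.~Nagata: \emph{On rational surfaces II}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. 33 (1960).

\bibitem[Sch95]{Sch} R.~Schwartz: \emph{The quasi-isometry classification of rank one lattices}, Publ. Math. IH\'ES 82 (1995).

\bibitem[Zim14]{Zim} S.~Zimmermann: \emph{The Cremona group of the plane is compactly presented}, arXiv:1408.4352.

\end{thebibliography}

\end{document}
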